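\documentclass{amsart}
\usepackage{amssymb,latexsym}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\e}{\epsilon}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{On Gowdy spacetimes with solvable targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a condition on Gowdy initial data which yields low velocity
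asymptotics. It bounds a weighted $L^{1}$ norm of the first derivatives,
its constant is optimal, and it is necessary at late times. The method
applies to wave maps into any solvable group of Iwasawa type, symmetric or
not. Every solution has an asymptotic velocity at every point, and generic
solutions have smooth expansions outside a closed set of Hausdorff dimension
zero. We deduce strong cosmic censorship for $T^{3}$ Gowdy solutions of the
Einstein--Maxwell--dilaton equations, for every value of the coupling constant.
\end{abstract}
\maketitle

\section{Introduction}

The question addressed here is how the structure of a cosmological
singularity can be read off from Cauchy data. We consider it for Gowdy
spacetimes with spatial topology $T^{3}$. These are foliated by flat
two-tori, labelled by $(\tau,\theta)\in\R\times S^{1}$, with metric
$e^{-\tau}[e^{P}(d\sigma+Qd\delta)^{2}+e^{-P}d\delta^{2}]$. In vacuum,
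\begin{align}
P_{\tau\tau}-e^{-2\tau}P_{\theta\theta}
&=e^{2P}(Q_{\tau}^{2}-e^{-2\tau}Q_{\theta}^{2}),\label{eq:g1}\\
Q_{\tau\tau}-e^{-2\tau}Q_{\theta\theta}
&=-2(P_{\tau}Q_{\tau}-e^{-2\tau}P_{\theta}Q_{\theta}),\label{eq:g2}
\end{align}
and the rest of the metric is found by integration. Solutions exist
globally \cite{mon}, and the singularity is at $\tau=\infty$. The low
velocity asymptotics are
\begin{equation}\label{eq:as}
P=v\tau+w+\cO(e^{-\e\tau}),\qquad
Q=q+e^{-2v\tau}[\psi+\cO(e^{-\e\tau})],\qquad 0<v<1,
\end{equation}
where $v,w,q,\psi$ are smooth functions of $\theta$. Throughout the paper,
$\cO(e^{-\e\tau})$ denotes a bound in every $C^{k}$ norm in $\theta$, with
$\e>0$ independent of $k$. Solutions of the form (\ref{eq:as}) were
constructed from the singularity in \cite{kr,ren}, and solutions with spikes,
where (\ref{eq:as}) fails, in \cite{rw}.

Ringstr\"om \cite{r1} gave a condition on Cauchy data implying
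(\ref{eq:as}). It requires $P_{\tau}$ to lie in $(0,1)$, certain higher order
energies of $Q$ to be small, and the starting time to be late. In \cite{r2} he
replaced it by conditions on the supremum of the first derivatives.
Chae and Chru\'sciel \cite{cc} proved related stability results, and obtained
expansions on an open dense set of $\theta$ for every solution. Ringstr\"om
then proved that an asymptotic velocity exists at every point \cite{r3}, and
that an open dense set of data leads to finitely many spikes and to an
inextendible spacetime \cite{r4}. More recent work concerns open sets of data
with bounces \cite{li,zhao} and the topology $S^{3}$ \cite{s3}.

The large data theory in \cite{cc,r3,r4} makes use of the Gowdy to Ernst
transformation, combined with the isometries of the hyperbolic plane.
Such transformations are special. If a Maxwell field and a dilaton with
coupling constant $a$ are added, the equations are still wave map equations,
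but the target is a symmetric space only for $a=0$ and $a^{2}=3$ \cite{ggk}.
For systems of this kind, Fuchsian solutions and global existence were
obtained in \cite{ntm,nar}, and cosmic censorship was proved for polarized
Einstein--Maxwell solutions in \cite{nr}. We know of no description of the
singularity for large data and general $a$.

The purpose of this paper is to sharpen the condition on the data, and to
develop the large data theory without such transformations. We prove the
following.
\begin{itemize}
\item Certain explicit $L^{1}$ averages of the first derivatives decrease with
time, and their limits determine the velocity. This yields a condition for
(\ref{eq:as}) which has an optimal constant, can be imposed at any time, and
allows the derivatives to be arbitrarily large pointwise
(Theorem \ref{thm:vac}).
\item Let the target be any solvable group of Iwasawa type. Then every
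solution has an asymptotic velocity at every point, and the averages
characterize the points at which there are low velocity expansions. The
remaining points form a countable set for a dense set of data, and a set of
Hausdorff dimension zero for a residual set of data (Theorem \ref{thm:main}).
\item For every $a\in\R$, a residual set of $T^{3}$ Gowdy
Einstein--Maxwell--dilaton data leads to curvature blow up along every causal
curve approaching the singularity, and to a $C^{2}$-inextendible spacetime
(Theorem \ref{thm:emd}).
\end{itemize}
The equations are also considered in $d>1$ space dimensions in \cite{r1}. Our
results concern $d=1$, the case which arises from Einstein's equations.

Several ingredients are taken from earlier work. The supremum estimates along
characteristics are those of \cite{mon,chr,r2}; see also \cite{ctz}. The device
of subtracting a velocity from $P_{\tau}$ appears in \cite{r2}. Chru\'sciel
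showed that a finite integral of the squared spatial derivative over a cone
implies pointwise decay, see \cite{chr} and \cite[Proposition 2.1]{cc}. The
range of velocities we find is the one predicted by the billiard picture
\cite{dhn}. In Section \ref{sec:exc} we use the invariant cone argument of
stable manifold theory, and random perturbations in the spirit of \cite{hsy}.

\section{The equations and an outline of the argument}

The system (\ref{eq:g1})--(\ref{eq:g2}) is the equation
\begin{equation}\label{eq:wm}
\nabla_{\tau}u_{\tau}-e^{-2\tau}\nabla_{\theta}u_{\theta}=0
\end{equation}
for a map $u$ into the hyperbolic plane with metric $dP^{2}+e^{2P}dQ^{2}$.
We consider (\ref{eq:wm}) for the following targets. All solutions are smooth,
and functions on $S^{1}=\R/2\pi\mathbb{Z}$ are regarded as periodic functions
on $\R$.

\begin{definition}
A simply connected Lie group $S$ with a left invariant Riemannian metric is of
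\textit{Iwasawa type} if its Lie algebra is an orthogonal sum
$\fs=\fa\oplus\fn$ of an abelian subalgebra and a non-zero ideal, the maps
$\Lambda_{c}=-\ad_{c}$, $c\in\fa$, are symmetric, and one of them is positive
definite on $\fn$.
\end{definition}

Then $\fn$ is nilpotent, and it is the orthogonal sum of spaces $\fn_{\alpha}$
on which $\Lambda_{c}=\alpha(c)$. Here $\alpha$ runs through a finite set of
linear forms on $\fa$, called the roots. With $N=\exp\fn$, we can write
$u=n\exp\beta$ with unique $n\in N$ and $\beta\in\fa$, and the metric is
\[
|d\beta|^{2}+\sum_{\alpha}e^{2\alpha(\beta)}|(n^{-1}dn)^{\alpha}|^{2}.
\]
Superscripts $\alpha$, $\fa$ and $\fn$ denote orthogonal projections. The role of
the interval $(0,1)$ is played by the non-empty open convex set
\[
\cA=\{c\in\fa:\ 0<\alpha(c)<1\ \text{for all roots}\ \alpha\}.
\]
No reflection symmetry of the roots is assumed. For the hyperbolic plane,
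$\beta=P$, $n=Q$ and $\cA=(0,1)$.

Define the $\fs$-valued functions
\[
A=u^{-1}u_{\tau},\qquad B=e^{-\tau}u^{-1}u_{\theta},\qquad X_{\pm}=A\pm B,
\]
and, for $c\in\fa$,
\begin{equation}\label{eq:V}
V_{c}(\tau,\theta)=\frac{1}{2\pi}\sum_{\pm}\int_{-1}^{1}
|X_{\pm}(\tau,\theta+e^{-\tau}z)-c|\,\frac{(1\pm z)\,dz}{\sqrt{1-z^{2}}}.
\end{equation}
This quantity is computed from the Cauchy data at time $\tau$. In vacuum,
\[
|X_{\pm}-c|^{2}=(P_{\tau}\pm e^{-\tau}P_{\theta}-c)^{2}
+e^{2P}(Q_{\tau}\pm e^{-\tau}Q_{\theta})^{2}.
\]
The general result is stated in Section \ref{sec:con}. Its consequence for
the problem of \cite{r1} is the following.

\begin{thm}\label{thm:vac}
Consider a solution to (\ref{eq:g1})--(\ref{eq:g2}), and let $\tau_{0}\in\R$. If
\begin{equation}\label{eq:crit}
V_{0}(\tau_{0},\theta)<1\quad\text{and}\quad V_{1}(\tau_{0},\theta)<1,
\end{equation}
then (\ref{eq:as}) holds near $\theta$, and
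$1-V_{1}(\tau_{0},\theta)\leq v(\theta)\leq V_{0}(\tau_{0},\theta)$.
If (\ref{eq:crit}) holds for all $\theta$, then (\ref{eq:as}) holds on $S^{1}$.
Conversely, if (\ref{eq:as}) holds on $S^{1}$, then (\ref{eq:crit}) holds for all
$\theta$ and all sufficiently large $\tau_{0}$.
\end{thm}

\textit{Remark}. Each weight in (\ref{eq:V}) has mass $1/2$. The condition
$\frac12\sup|X_{+}|^{2}+\frac12\sup|X_{-}|^{2}<1$ of \cite[Theorem 2]{r2}
therefore implies $V_{0}<1$. The weights belong to $L^{p'}$ for every $p'<2$.
Thus, for $p>2$, (\ref{eq:crit}) holds whenever the functions $X_{\pm}-1/2$
of $z$ lie in a fixed ball of $L^{p}(-1,1)$, however large their supremum.
In Section \ref{sec:pol} we show that the bounds on $v$ are attained.

Let us outline the proof. In the past light cone of a point of the singularity,
the equations for $X_{\pm}$ are autonomous, and the weights in (\ref{eq:V})
form an invariant measure for their linear part. For every $c\in\bar{\cA}$,
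the $L^{1}$ and $L^{2}$ norms of $X-c$ with respect to this measure decrease.
Since $\cA$ is open, there are enough monotone quantities to force $X_{\pm}$ to
converge to a vector $v\in\fa$. If $v\in\cA$, the $\fn$-components are damped,
and expansions follow. If $v\notin\bar{\cA}$, there is a growing mode which has
to be absent. If $v\in\partial\cA$, the convergence is exponential, and a
perturbation of the data moves $v$ off the boundary. In both cases the data lie
on a Lipschitz hypersurface which moves with $\theta$ in a Lipschitz manner.
Almost all data therefore meet each such hypersurface for only finitely many
$\theta$.

\section{Global existence}

For $Z,Z'\in\fs$, viewed as left invariant fields, let
$\Gamma(Z)Z'=\nabla_{Z}Z'$. The map $\Gamma(Z)$ is skew symmetric, and
$\Gamma(Z)Z'-\Gamma(Z')Z=[Z,Z']$. Since $\Lambda_{c}$ is symmetric and
$[\fs,\fs]\subset\fn$, the Koszul formula gives
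\begin{equation}\label{eq:gamma}
\Gamma(Z)Z=-\ad_{Z}^{*}Z,\qquad \Gamma(c)=0,\qquad \Gamma(Z)c=\Lambda_{c}Z
\qquad(c\in\fa).
\end{equation}
Equation (\ref{eq:wm}) and the identity
$\nabla_{\tau}u_{\theta}=\nabla_{\theta}u_{\tau}$ read
\begin{equation}\label{eq:AB}
A_{\tau}=e^{-\tau}B_{\theta}-\Gamma(A)A+\Gamma(B)B,\qquad
B_{\tau}=e^{-\tau}A_{\theta}-B-[A,B].
\end{equation}
With $L_{\pm}=\partial_{\tau}\mp e^{-\tau}\partial_{\theta}$, this is equivalent to
\begin{equation}\label{eq:X}
L_{\pm}X_{\pm}+\Gamma(X_{\mp})X_{\pm}=\tfrac12(X_{\mp}-X_{\pm}).
\end{equation}
Hence the derivative of $|X_{\pm}|$ along $L_{\pm}$ is bounded in absolute value by
$(|X_{+}|+|X_{-}|)/2$, and $X$ is a priori bounded on compact sets. Since
(\ref{eq:X}) is a semilinear hyperbolic system in one space dimension,
smooth data yield smooth solutions for all $\tau\in\R$, which depend smoothly
on the data. The second equation in (\ref{eq:AB}) is the integrability
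condition needed to recover $u$.

For $c\in\fa$ and $Y_{\pm}=X_{\pm}-c$, (\ref{eq:gamma}) yields
\begin{equation}\label{eq:Y}
L_{\pm}Y_{\pm}+\Gamma(Y_{\mp})Y_{\pm}=-\tfrac12Y_{\pm}+M_{c}Y_{\mp},
\qquad M_{c}=\tfrac12-\Lambda_{c}.
\end{equation}
The operator norm of $M_{c}$ is $\frac12+\lambda_{c}$, where $\lambda_{c}=0$
for $c\in\bar{\cA}$ and $\lambda_{c}>0$ otherwise.

Let $J$ be a compact interval, possibly a point, and let $J_{\tau}$ be the set of
$\theta$ within distance $e^{-\tau}$ of $J$. For a pair $Z=(Z_{+},Z_{-})$, let
$\|Z\|(\tau)=\max_{\pm}\sup_{J_{\tau}}|Z_{\pm}(\tau,\cdot)|$. This is a locally
Lipschitz function of $\tau$ if $Z$ is smooth. Differential inequalities for
such functions are understood to hold almost everywhere.

\begin{lemma}\label{lem:lin}
Assume that $Z$ is smooth and
\[
L_{\pm}Z_{\pm}+\Omega_{\pm}Z_{\pm}=-(\tfrac12+k)Z_{\pm}+MZ_{\mp}+F_{\pm},
\]
where the $\Omega_{\pm}$ are skew symmetric and $|M|\leq\frac12+\lambda$. Then
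\[
\|Z\|'\leq(\lambda-k)\|Z\|+\|F\|.
\]
\end{lemma}

\textit{Proof}. A characteristic through a point of $J_{\tau+h}$ lies in $J_{s}$ at
all earlier times $s$. Integrating along it gives
\[
\|Z\|(\tau+h)\leq e^{-(\frac12+k)h}\|Z\|(\tau)+\int_{\tau}^{\tau+h}
e^{-(\frac12+k)(\tau+h-s)}[(\tfrac12+\lambda)\|Z\|+\|F\|]\,ds.
\]
Subtract $\|Z\|(\tau)$, divide by $h$ and let $h\to0$. $\hfill\Box$

\section{The polarized case}\label{sec:pol}

The weights are found by considering $Q=0$. Fix $\theta_{0}$ and
$J=\{\theta_{0}\}$. We call the union of the $\{\tau\}\times J_{\tau}$ the
\textit{cone} over $\theta_{0}$, and use on it the coordinates $\tau$ and
$z=e^{\tau}(\theta-\theta_{0})\in[-1,1]$. In these coordinates,
\[
e^{-\tau}\partial_{\theta}=\partial_{z},\qquad
L_{\pm}=\partial_{\tau}+(z\mp1)\partial_{z},\qquad
[L_{\pm},\partial_{z}]=-\partial_{z}.
\]
In particular, (\ref{eq:X}) is autonomous. Let $\rho=\sqrt{1-z^{2}}$, and for a pair
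$f=(f_{+},f_{-})$ define the average
\[
\cI[f](\tau)=\frac{1}{2\pi}\int_{-1}^{1}[(1+z)f_{+}+(1-z)f_{-}]\frac{dz}{\rho}.
\]
Then $\cI[1]=1$ and $V_{c}(\cdot,\theta_{0})=\cI[|X-c|]$.

\begin{lemma}\label{lem:mean}
If $f$ is $C^{1}$ and $L_{\pm}f_{\pm}=\frac12(f_{\mp}-f_{\pm})+g_{\pm}$, then
$\cI[f]'=\cI[g]$.
\end{lemma}

\textit{Proof}. Since $(z\mp1)(1\pm z)/\rho=\mp\rho$, we have
\[
2\pi(\cI[f]'-\cI[g])=\int_{-1}^{1}
\Big[\rho\,\partial_{z}(f_{+}-f_{-})-\frac{z}{\rho}(f_{+}-f_{-})\Big]dz.
\]
The integrand is $\partial_{z}[\rho(f_{+}-f_{-})]$, and $\rho(\pm1)=0$.
$\hfill\Box$

If $Q=0$, the lemma applies to $X_{\pm}=P_{\tau}\pm e^{-\tau}P_{\theta}$ with $g=0$.
Since $X_{\pm}\to v(\theta_{0})$ in the cone (see Proposition \ref{prop:vel}), we
obtain $v(\theta_{0})=\cI[X]$ at all times. This is the classical Poisson type formula
for the linear equation. Consequently, $v=V_{0}$ for all polarized data with
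$X_{\pm}\geq0$, and $v=1-V_{1}$ for all polarized data with $X_{\pm}\leq1$.
The solutions $P=\tau$ and $P=0$ show that neither inequality in
(\ref{eq:crit}) can be replaced by a non-strict one.

\section{Energies}

In the general case, the conservation law is replaced by a family of
monotonicity formulae.

\begin{lemma}\label{lem:mon}
Let $c\in\bar{\cA}$. Then $\|X-c\|$, for any $J$, and $V_{c}(\cdot,\theta_{0})$ are
non-increasing. Furthermore,
\begin{equation}\label{eq:diss}
\frac{d}{d\tau}\cI[|X-c|^{2}]=-\frac{2}{\pi}\int_{-1}^{1}
[\ip{A}{\Lambda_{c}A}+\ip{B}{(1-\Lambda_{c})B}]\frac{dz}{\rho}\leq0.
\end{equation}
\end{lemma}

\textit{Proof}. The first statement follows from (\ref{eq:Y}) and Lemma
\ref{lem:lin}. Let $f_{\pm}=(|Y_{\pm}|^{2}+\e^{2})^{1/2}$ with $\e>0$. Since $\Gamma(Y_{\mp})$ is
skew symmetric and $|M_{c}|=1/2$,
\[
f_{\pm}L_{\pm}f_{\pm}\leq-\tfrac12f_{\pm}^{2}+\tfrac12(\e^{2}+|Y_{+}||Y_{-}|)
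\leq\tfrac12f_{\pm}(f_{\mp}-f_{\pm}).
\]
By Lemma \ref{lem:mean}, $\cI[f]$ is non-increasing. Letting $\e\to0$ gives the
statement about $V_{c}$. Finally, $f_{\pm}=|Y_{\pm}|^{2}$ satisfies the equation of
Lemma \ref{lem:mean} with
\[
g_{\pm}=-\tfrac12(|Y_{+}|^{2}+|Y_{-}|^{2})+2\ip{Y_{+}}{M_{c}Y_{-}}
=-2\ip{A}{\Lambda_{c}A}-2\ip{B}{(1-\Lambda_{c})B}.
\]
Here we inserted $Y_{\pm}=A-c\pm B$ and used $\Lambda_{c}c=0$. $\hfill\Box$

\textit{Remark}. For an arbitrary Riemannian target, let $A=u_{\tau}$ and
$B=e^{-\tau}u_{\theta}$. Then (\ref{eq:X}) holds in the form
$\nabla_{L_{\pm}}X_{\pm}=\frac12(X_{\mp}-X_{\pm})$. Lemma \ref{lem:lin} holds
with $\nabla_{L_{\pm}}$ in place of $L_{\pm}+\Omega_{\pm}$, and Lemma \ref{lem:mon}
holds with $c=0$ and $\Lambda_{0}=0$. The proofs are unchanged.

\section{Convergence}

In this section, $J=\{\theta_{0}\}$, and we write
$\|Z\|_{1}=\|Z\|+\|\partial_{z}Z\|$. The first step does not require a group
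structure.

\begin{prop}\label{prop:speed}
Let $u$ solve (\ref{eq:wm}), with values in any Riemannian manifold whose curvature
tensor $R$ is bounded. Then, uniformly in the cone, $B$ and
$\nabla_{z}X_{\pm}$ tend to zero, and $|X_{+}|$ and $|X_{-}|$ tend to one and the
same constant.
\end{prop}

\textit{Proof}. By Lemma \ref{lem:mon}, $X$ is bounded as $\tau\to\infty$, and
$|B|^{2}$ is integrable with respect to $dz\,d\tau$ on $[0,\infty)\times[-1,1]$.
Let $W_{\pm}=\nabla_{z}X_{\pm}$. Since $u_{*}L_{\pm}=X_{\mp}$ and
$u_{*}\partial_{z}=B$, commuting derivatives gives
\[
\nabla_{L_{\pm}}W_{\pm}=-\tfrac32W_{\pm}+\tfrac12W_{\mp}+R(X_{\mp},B)X_{\pm}.
\]
By Lemma \ref{lem:lin},
\begin{equation}\label{eq:W}
\|W\|'\leq-\|W\|+C\sup_{z}|B|.
\end{equation}
Thus $W$ is bounded. By the equation, all first covariant derivatives of $X_{\pm}$ in
the coordinates $(\tau,z)$ are then bounded. It follows that $|B|^{2}$ is uniformly
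Lipschitz. Being integrable, it tends to zero uniformly, and (\ref{eq:W}) gives
$\|W\|\to0$. Hence $|X_{\pm}|^{2}-\cI[|X|^{2}]\to0$ uniformly, and $\cI[|X|^{2}]$
converges by (\ref{eq:diss}). $\hfill\Box$

From now on the target is $S$. Its curvature is bounded by homogeneity.

\begin{prop}\label{prop:vel}
There is a $v=v(\theta_{0})\in\fa$ such that $\|X-v\|_{1}\to0$.
\end{prop}

\textit{Proof}. Since $W_{\pm}=\partial_{z}X_{\pm}+\Gamma(B)X_{\pm}$, Proposition
\ref{prop:speed} gives $\|\partial_{z}X\|\to0$ and
$\|X-\cI[X]\|\to0$. Let $c\in\cA$. Then $\Lambda_{c}$ is positive definite on $\fn$, so
$|A^{\fn}|^{2}$ is integrable by (\ref{eq:diss}). It is also uniformly
Lipschitz, whence $A^{\fn}\to0$ uniformly. Moreover,
\[
2\ip{c}{\cI[X]}=|c|^{2}+\cI[|X|^{2}]-\cI[|X-c|^{2}],
\]
and the right hand side converges by (\ref{eq:diss}). Since $\cA$ spans $\fa$,
$\cI[X]^{\fa}$ converges. $\hfill\Box$

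The next lemma will be needed for $v\in\partial\cA$, where the linearized
equations do not give decay.

\begin{lemma}\label{lem:exp}
If $v\in\bar{\cA}$, then $\|X-v\|$ decays exponentially.
\end{lemma}

\textit{Proof}. Let $Y=X-v$. Differentiating (\ref{eq:Y}) and applying Lemma
\ref{lem:lin} with $k=1$, we find
$\|\partial_{z}Y\|'\leq(-1+C\|Y\|)\|\partial_{z}Y\|$. Thus
$\|\partial_{z}Y\|\leq Ce^{-\tau/2}$, and it suffices to estimate
$y=(\hat{A},B)$ at $z=0$, where $\hat{A}=A-v$. By (\ref{eq:gamma}) and (\ref{eq:AB}),
\begin{align*}
\hat{A}'&=-\Lambda_{v}\hat{A}-\Gamma(\hat{A})\hat{A}+\Gamma(B)B+O(e^{-\tau/2}),\\
B'&=-(1-\Lambda_{v})B-[\hat{A},B]+O(e^{-\tau/2}).
\end{align*}
Let $\fs_{\mu}=\ker(\Lambda_{v}-\mu)$, and let $y^{s}$ be the component of $y$
orthogonal to $\fs_{0}\times\fs_{1}$. The linear part of the system is symmetric.
It vanishes on $\fs_{0}\times\fs_{1}$, and is negative definite on the orthogonal
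complement since $v\in\bar{\cA}$.

As $\Lambda_{v}$ is a symmetric derivation, $[\fs_{0},\fs_{1}]\subset\fs_{1}$, and
$\ad_{Z}^{*}Z\in\fs_{0}$ for $Z\in\fs_{\mu}$. The quadratic part of the system therefore
maps $\fs_{0}\times\fs_{1}$ into itself. Consequently, for some $\kappa>0$,
\[
|y^{s}|'\leq(-\kappa+C|y|)|y^{s}|+Ce^{-\tau/2}.
\]
Since $y\to0$, $y^{s}$ decays exponentially. Finally, the quadratic part is orthogonal
to $y$, because
$\ip{B}{[\hat{A},B]}=-\ip{B}{\Gamma(B)\hat{A}}=\ip{\hat{A}}{\Gamma(B)B}$.
Hence $(|y|^{2})'=O(|y^{s}|^{2}+e^{-\tau/2})$. Integrating from $\tau$ to $\infty$
proves the lemma. $\hfill\Box$

\section{Expansions}

\begin{prop}\label{prop:exp}
Assume that $v(\theta_{0})\in\cA$. Then there are a compact interval $J$ with
$\theta_{0}$ in its interior, an $\e>0$, and smooth maps $v:J\to\cA$, $w:J\to\fa$, $q:J\to N$ and
$r:J\to\fn$, such that on $J$
\begin{equation}\label{eq:exp}
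\begin{aligned}
\beta_{\tau}&=v+\cO(e^{-\e\tau}),&\beta&=v\tau+w+\cO(e^{-\e\tau}),\\
\log n&=\log q+\cO(e^{-\e\tau}),&\quad
e^{2\Lambda_{\beta}}n^{-1}n_{\tau}&=r+\cO(e^{-\e\tau}).
\end{aligned}
\end{equation}
\end{prop}

\textit{Proof}. Let $c=v(\theta_{0})$ and $Y=X-c$. Choose $\gamma>0$ such that
$2\gamma\leq\alpha(c)\leq1-2\gamma$ for all roots. Then $M_{c}$ has norm at most
$\frac12-2\gamma$ on $\fn$. Given $\e_{0}>0$, Proposition \ref{prop:vel} and continuity
provide a time $T\geq0$ and an interval $J$ such that $\|Y\|(T)\leq\e_{0}$. By Lemma
\ref{lem:mon}, this bound holds for all $\tau\geq T$.

Let $x_{k}=\|\partial_{\theta}^{k}Y^{\fa}\|$ and
$y_{k}=\|\partial_{\theta}^{k}Y^{\fn}\|$. By (\ref{eq:gamma}),
$\Gamma(Y_{\mp})Y_{\pm}=\Gamma(Y^{\fn}_{\mp})Y_{\pm}$, and the $\fa$-component of this
expression is bilinear in $Y_{+}^{\fn}$ and $Y_{-}^{\fn}$. Apply
$\partial_{\theta}^{k}$, which commutes with $L_{\pm}$, to the two components of
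(\ref{eq:Y}). Lemma \ref{lem:lin} gives
\[
x_{k}'\leq C_{k}\sum_{j=0}^{k}y_{j}y_{k-j},\qquad
y_{k}'\leq(-2\gamma+C\e_{0})y_{k}+C_{k}\sum_{j<k}y_{j}(x_{k-j}+y_{k-j}),
\]
where $C$ is independent of $k$. We fix $\e_{0}$ so that $C\e_{0}\leq\gamma$, and so that
$\gamma\leq\alpha\leq1-\gamma$ on the ball of radius $\e_{0}$ about $c$ for all roots.

We claim that $x_{k}$ is bounded and that $y_{k}\leq C_{k}(1+\tau)^{k}e^{-\gamma\tau}$.
This is clear for $k=0$. If it holds for smaller indices, then
\[
(x_{k}+y_{k})'\leq C_{k}e^{-\gamma\tau/2}(1+x_{k}+y_{k}),
\]
so that $x_{k}+y_{k}$ is bounded. Then
$y_{k}'\leq-\gamma y_{k}+C_{k}(1+\tau)^{k-1}e^{-\gamma\tau}$, and the claim follows.

In what remains, $\e$ is decreased finitely many times. We have shown that $A^{\fn}$
and $B^{\fn}$ are $\cO(e^{-\e\tau})$, and that $\beta_{\tau}=A^{\fa}$ is bounded in every
$C^{k}(J)$. Hence $B^{\fa}=e^{-\tau}\beta_{\theta}=\cO(e^{-\e\tau})$, and (\ref{eq:AB})
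gives $\beta_{\tau\tau}=\cO(e^{-\e\tau})$. This proves the first line of
(\ref{eq:exp}), with $|v-c|\leq\e_{0}$. It follows that $e^{-\Lambda_{\beta}}$ and
$e^{2\Lambda_{\beta}-2\tau}$, restricted to $\fn$, are $\cO(e^{-\e\tau})$.

Let $\omega_{0}=n^{-1}n_{\tau}$ and $\omega_{1}=n^{-1}n_{\theta}$. Then
$\omega_{0}=e^{-\Lambda_{\beta}}A^{\fn}=\cO(e^{-\e\tau})$. Thus the curves
$n(\cdot,\theta)$ have uniformly bounded length in a left invariant metric on $N$, and
stay in a compact set. Differentiating $n_{\tau}=n\omega_{0}$ and using Gr\"onwall's
lemma, we find that $\log n$ is bounded in every $C^{k}(J)$, and then that it converges
as stated. In particular, $\omega_{1}$ is bounded in every $C^{k}(J)$.

Finally, let $\varpi_{i}=e^{2\Lambda_{\beta}}\omega_{i}$. Equation (\ref{eq:wm}) has the
Lagrangian $|A|^{2}-|B|^{2}$, and variation of $n$ gives
\[
\partial_{\tau}\varpi_{0}-\ad_{\omega_{0}}^{*}\varpi_{0}
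=e^{-2\tau}(\partial_{\theta}\varpi_{1}-\ad_{\omega_{1}}^{*}\varpi_{1}),
\]
the adjoints being taken in $\fn$. Both $\omega_{0}$ and the right hand side are
$\cO(e^{-\e\tau})$. By Gr\"onwall's lemma, $\varpi_{0}$ is bounded in every
$C^{k}(J)$. Hence $\partial_{\tau}\varpi_{0}=\cO(e^{-\e\tau})$, and the last
statement of (\ref{eq:exp}) follows. $\hfill\Box$

\section{Exceptional points}\label{sec:exc}

We call $\theta$ \textit{exceptional} if $v(\theta)\notin\cA$. Let
$\cE=C^{1}([-1,1],\fs\times\fs)$, with the norm $\|\cdot\|_{1}$. On a cone, we regard
$X(\tau)$ as an element of $\cE$.

\begin{definition}
A closed set $\cZ\subset\cE$ is \textit{$m$-thin} if there are an
$m$-dimensional space $E\subset\cE$ of constant functions and an $\eta>0$ such that
\begin{equation}\label{eq:thin}
\|Z'-Z-e\|_{1}\geq\eta\|e\|_{1}\quad\text{for all } Z,Z'\in\cZ\text{ and } e\in E.
\end{equation}
\end{definition}

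Observe that if a set satisfies (\ref{eq:thin}), then so does its closure.

\begin{lemma}\label{lem:thin}
There is a countable family of $1$-thin sets such that, whenever $v\notin\cA$, one of
them contains $X(T)$ for all large $T$. If $\dim\fa\geq2$, there is a $2$-thin set which
contains $X(T)$ for all large $T$ whenever $v=0$.
\end{lemma}

\textit{Proof}. We shall compare two solutions $X$ and $X'$ on cones. Since the
system is autonomous, we may shift time so that the comparison starts at $\tau=0$.
Let $D=X'-X$.

\textbf{Velocities outside $\bar{\cA}$}. Fix $c\notin\bar{\cA}$, so that
$\lambda=\lambda_{c}>0$. Consider the set of all values $X(T)$ of solutions with
$\|X(\tau)-c\|_{1}\leq\e$ for $\tau\geq T$. We show that it satisfies (\ref{eq:thin})
if $\e=\e(c)$ is small. This suffices, since countably many of the open balls with centre $c$ and
radius $\e(c)$ cover the complement of $\bar{\cA}$, and Proposition \ref{prop:vel}
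applies.

For two such solutions, (\ref{eq:Y}) gives
\[
L_{\pm}D_{\pm}=-\tfrac12D_{\pm}+M_{c}D_{\mp}+F_{\pm},\qquad
\|F\|_{1}\leq C\e\|D\|_{1}.
\]
The map $(x_{+},x_{-})\mapsto(-\frac12x_{+}+M_{c}x_{-},-\frac12x_{-}+M_{c}x_{+})$ on
$\fs\times\fs$ is symmetric, and its largest eigenvalue is $\lambda$. Choose
$0<\kappa\leq\min(1,\lambda)$ such that the other eigenvalues are at most
$\lambda-\kappa$. Write the value of $D$ at $z=0$ as $x^{u}+x^{s}$, with $x^{u}$ in
the top eigenspace and $x^{s}$ orthogonal to it. Let $G=\|\partial_{z}D\|$ and
$\Theta=|x^{u}|+|x^{s}|+G$, so that $\|D\|_{1}\leq C\Theta$. Evaluating the equation
at $z=0$, and applying Lemma \ref{lem:lin} to $\partial_{z}D$, we get
\begin{align*}
|x^{u}|'&\geq\lambda|x^{u}|-C_{1}G-C\e\Theta,\\
|x^{s}|'&\leq(\lambda-\kappa)|x^{s}|+C_{1}G+C\e\Theta,\\
G'&\leq(\lambda-1)G+C\e\Theta,
\end{align*}
with constants independent of $\e$. Let $K=4C_{1}+1$ and
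$H(D)=|x^{u}|-|x^{s}|-KG$. Then
\[
H'-(\lambda-\kappa/2)H\geq[\kappa/2-C(K+2)\e]\Theta\geq0
\]
if $\e$ is small. Since $H$ is bounded and $\lambda-\kappa/2>0$, we must have
$H(D(0))\leq0$. Now $H$ is a Lipschitz function on $\cE$, and $H(e)=|e|$ for constant
$e$ in the top eigenspace. Thus $|e|\leq C\|D(0)-e\|_{1}$ for such $e$, which is
(\ref{eq:thin}).

\textbf{Velocities in $\partial\cA$}. The boundary is a finite union of sets $\Pi$ of
the form $\bar{\cA}\cap\{\alpha=0\}$ or $\bar{\cA}\cap\{\alpha=1\}$. We also allow
$\Pi=\{0\}$. Let $E_{0}$ be the orthogonal complement of $\ker\alpha$ in $\fa$ in the first two cases,
and $E_{0}=\fa$ in the last. Consider the set of all values $X(T)$ of solutions with
\[
v\in\Pi,\qquad\int_{T}^{\infty}\|X-v\|\,d\tau\leq\e.
\]
By Lemma \ref{lem:exp}, every solution with $v\in\Pi$ satisfies this for large $T$.
For two such solutions, with velocities $v$ and $v'$, (\ref{eq:gamma}) and (\ref{eq:X})
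give
\begin{gather*}
L_{\pm}D_{\pm}=-\tfrac12D_{\pm}+M_{v'}D_{\mp}+F_{\pm},\\
F_{\pm}=-\Gamma(X_{\mp}-v)D_{\pm}-\Gamma(D_{\mp})(X'_{\pm}-v').
\end{gather*}
Since $|M_{v'}|=1/2$, we have
$\|D\|'\leq\|F\|\leq C(\|X-v\|+\|X'-v'\|)\|D\|$. If $\e$ is small, Gr\"onwall's lemma
yields $\int_{0}^{\infty}\|F\|d\tau\leq\frac13\|D(0)\|$.

Let $b\in E_{0}$ and $e=(b,b)$. Then $e$ solves the above system with $F=0$, and $b$ is
orthogonal to $v'-v$. Applying Lemma \ref{lem:lin} to $D-e$ and letting
$\tau\to\infty$, we obtain
\[
|b|\leq|v'-v-b|\leq\|D(0)-e\|+\tfrac13\|D(0)\|
\leq\tfrac43\|D(0)-e\|+\tfrac13|b|.
\]
This is (\ref{eq:thin}) with $\eta=1/2$, for a space of dimension $\dim E_{0}$.
$\hfill\Box$

Next we let $\theta$ vary. Let $\cD$ be an open subset of a separable Fr\'echet space,
whose elements $\bd$ parametrize solutions $X$ which are periodic in $\theta$. Let
$\Phi_{T}(\bd,\theta)\in\cE$ be the value of $X(T)$ on the cone over $\theta$. We assume
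that $\Phi_{T}$ is $C^{1}$, in the sense that it is continuous and its directional derivatives exist and
are jointly continuous. We also assume the following.
\begin{equation}\label{eq:sub}
\begin{gathered}
\text{For all $\bd$, $\theta$, integers $T\geq0$ and constant $e\in\cE$,}\\
\text{there is a direction $f$ with $\partial_{f}\Phi_{T}(\bd,\theta)=e$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:prev}
Let $\{\cZ_{j}\}$ be a countable family of $1$-thin sets. Then, for a dense set of
$\bd\in\cD$, there are only countably many $\theta$ such that
$\Phi_{T}(\bd,\theta)\in\cZ_{j}$ for some $j$ and some integer $T\geq0$. If the sets are
$2$-thin, then for a dense set of $\bd$ there is no such $\theta$.
\end{lemma}

\textit{Proof}. Let $\bd_{0}\in\cD$, and let $(f_{i})$ be a dense sequence in the
Fr\'echet space. If the numbers $\e_{i}>0$ are small enough, the series
\[
\bd(s)=\bd_{0}+\sum_{i}\e_{i}s_{i}f_{i},\qquad s\in\mathcal{K}=[-1,1]^{\mathbb{N}},
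\]
converges uniformly and takes its values in a prescribed neighbourhood of $\bd_{0}$.
Give $\mathcal{K}$ the product of the normalized Lebesgue measures. Fix $T$ and an
$m$-thin set $\cZ$, and write $\Phi(s,\theta)=\Phi_{T}(\bd(s),\theta)$. It suffices to prove that
for almost every $s$, the set of $\theta$ with $\Phi(s,\theta)\in\cZ$ is finite if
$m=1$ and empty if $m=2$.

Let $e_{1},\dots,e_{m}$ be a basis of $E$, and let $e(b)=\sum b_{l}e_{l}$ for $b\in\R^{m}$.
By (\ref{eq:sub}) and density, at each point of $\mathcal{K}\times S^{1}$ there are
distinct indices $i_{1},\dots,i_{m}$ such that
\[
\Big\|\sum_{l}b_{l}\,\partial_{f_{i_{l}}}\Phi_{T}-e(b)\Big\|_{1}
<\frac{\eta}{2}\|e(b)\|_{1}\quad\text{for all } b\neq0.
\]
This persists on a neighbourhood $O\times J$ of the point, where $O$ is a product of compact intervals
and $J$ is a compact interval. Finitely many such neighbourhoods cover
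$\mathcal{K}\times S^{1}$, so we may restrict attention to one of them. On it,
$\|\partial_{\theta}\Phi\|_{1}\leq C$.

Suppose that $\Phi$ maps $(s,\theta)$ and $(s',\theta')$ in $O\times J$ into $\cZ$, and
that $s$ and $s'$ differ only in the coordinates $i_{1},\dots,i_{m}$. With
$b_{l}=\e_{i_{l}}(s'_{i_{l}}-s_{i_{l}})$, (\ref{eq:thin}) gives
\[
\eta\|e(b)\|_{1}\leq\|\Phi(s',\theta')-\Phi(s,\theta)-e(b)\|_{1}
\leq\frac{\eta}{2}\|e(b)\|_{1}+C|\theta'-\theta|.
\]
Thus, when the other coordinates are fixed, $\Phi^{-1}(\cZ)\cap(O\times J)$ is the graph
of a Lipschitz map $\theta\mapsto(s_{i_{1}},\dots,s_{i_{m}})$ defined on a subset of $J$.
If $m=2$, the image of this map has measure zero. If $m=1$, almost every value has
finitely many preimages, since the number of preimages is integrable by the area formula
\cite[3.2.3]{fed}.

The set $\Phi^{-1}(\cZ)\cap(O\times J)$ is compact. For each $k$, the set of $s$ whose
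fibre has at least $k$ points is therefore $\sigma$-compact, hence measurable. Fubini's
theorem completes the proof. $\hfill\Box$

\section{Conclusions}\label{sec:con}

Given $\tau_{0}\in\R$, we identify the Cauchy data for maps $\R\times S^{1}\to S$ with the
elements $(\beta+\log n,A)|_{\tau=\tau_{0}}$ of the Fr\'echet space
$C^{\infty}(S^{1},\fs\times\fs)$.

\begin{thm}\label{thm:main}
Let $S$ be of Iwasawa type. For every solution $u:\R\times\R\to S$ to (\ref{eq:wm}) and
every $\theta$, the following holds.
\begin{enumerate}
\item[(i)] There is a $v(\theta)\in\fa$ such that $A\to v(\theta)$ and $B\to0$
uniformly in the cone over $\theta$, together with their first derivatives in $(\tau,z)$.
\item[(ii)] For every $c\in\bar{\cA}$, $V_{c}(\tau,\theta)$ is non-increasing in $\tau$
and converges to $|v(\theta)-c|$.
\item[(iii)] The following are equivalent: $v(\theta)\in\cA$; the conclusion of
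Proposition \ref{prop:exp} holds near $\theta$; there are $\tau\in\R$ and $c\in\cA$ with
\begin{equation}\label{eq:critS}
V_{c}(\tau,\theta)<\mathrm{dist}(c,\partial\cA).
\end{equation}
\end{enumerate}
For data on $S^{1}$, the following holds in addition.
\begin{enumerate}
\item[(iv)] The set of pairs $(\bd,\theta)$ with $v(\theta)\in\cA$ is open. The compact
set of exceptional points is countable for a dense set of data, and has Hausdorff
dimension zero for a residual set of data.
\item[(v)] If $\dim\fa\geq2$, then $v$ vanishes nowhere for a residual set of data.
\end{enumerate}
\end{thm}

\textit{Proof}. Part (i) follows from Proposition \ref{prop:vel} and (\ref{eq:X}). Part
(ii) follows from (i) and Lemma \ref{lem:mon}. If $v(\theta)\in\cA$, then Proposition
\ref{prop:exp} applies, and (\ref{eq:critS}) holds with $c=v(\theta)$ for large $\tau$.
Conversely, (\ref{eq:critS}) implies $v(\theta)\in\cA$ by (ii). So does the conclusion of
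Proposition \ref{prop:exp}, since $\beta_{\tau}=A^{\fa}$. This proves (iii). The
openness in (iv) holds because $V_{c}(\tau,\theta)$ is continuous in $(\bd,\theta)$.

Let us verify (\ref{eq:sub}). For $T\geq0$, the cone at time $T$ is an arc of length at
most $2$. Near this arc, replace $X(T)$ by $X(T)+te$, and recover $u$ by integrating
$u^{-1}u_{\theta}=e^{T}B$. Using a cut-off function, we obtain a smooth curve of data on
$S^{1}$ at time $T$. Solving to the time $\tau_{0}$ gives a smooth curve $\bd_{t}$ with
$\bd_{0}=\bd$ and $\Phi_{T}(\bd_{t},\theta)=\Phi_{T}(\bd,\theta)+te$. Its tangent is the
required direction.

By Lemmas \ref{lem:thin} and \ref{lem:prev}, the exceptional set is countable for a dense
set of data. For a positive integer $k$, consider the data whose exceptional set can be
covered by finitely many open intervals $I_{l}$ with $\sum|I_{l}|^{1/k}<1/k$. They form
an open set, by the openness just proved and the compactness of $S^{1}$. This set is
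dense, since compact countable sets have such coverings. Intersecting over $k$ proves (iv).

Finally, let $\cZ$ be the $2$-thin set of Lemma \ref{lem:thin}. For each integer
$T\geq0$, the data with $\Phi_{T}(\bd,\theta)\in\cZ$ for some $\theta$ form a closed set.
It has empty interior by Lemma \ref{lem:prev}. These sets cover all data for which $v$
has a zero, which proves (v). $\hfill\Box$

\textit{Proof of Theorem \ref{thm:vac}}. By (ii), $|v|\leq V_{0}$ and $|v-1|\leq V_{1}$.
Thus (\ref{eq:crit}) implies the stated bounds and $0<v(\theta)<1$. By (\ref{eq:exp}),
$P$ has the required form near $\theta$, and
$Q_{\tau}=e^{-2v\tau-2w}[r+\cO(e^{-\e\tau})]$. Integration gives (\ref{eq:as}) with
$\psi=-re^{-2w}/(2v)$. The coefficients are unique, so local expansions combine to give
expansions on $S^{1}$.

Conversely, if (\ref{eq:as}) holds, then $v=\lim P/\tau$ is the velocity in (i). By (ii),
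each $\theta$ satisfies (\ref{eq:crit}) at some time. By continuity, monotonicity and
compactness, one time serves for all $\theta$, and so does every later time. $\hfill\Box$

\section{Curvature blow up}

Consider the Einstein--Maxwell--dilaton equations with Lagrangian
\[
R-2|d\varphi|^{2}-e^{-2a\varphi}\mathcal{F}_{\mu\nu}\mathcal{F}^{\mu\nu},\qquad a\in\R.
\]
By a Gowdy solution we mean a solution on $\R\times T^{3}$ of the form
\begin{gather*}
g=e^{2\nu-2U}(-e^{-2\tau}d\tau^{2}+d\theta^{2})+e^{2U}(d\sigma+Qd\delta)^{2}
+e^{-2U-2\tau}d\delta^{2},\\
\mathcal{F}=d(\chi_{1}d\sigma+\chi_{2}d\delta),
\end{gather*}
where $\nu$ and $y=(U,\varphi,\chi_{1},\chi_{2},Q)$ are functions of
$(\tau,\theta)\in\R\times S^{1}$. In vacuum, $2U=P-\tau$.

We use the standard Ernst reduction with respect to $\partial_{\sigma}$. It is given in
\cite{ggk} for a timelike Killing field; for a spacelike one, the Maxwell terms in the
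target metric have the opposite sign. On the universal cover, $\chi_{2}$ and $Q$ are
replaced by a magnetic potential $\mu$ and a twist potential $\zeta$. The evolution
equations are then equivalent to (\ref{eq:wm}) for $u=(U,\varphi,\chi_{1},\mu,\zeta)$,
with the target metric
\[
dU^{2}+d\varphi^{2}+e^{-2U-2a\varphi}d\chi_{1}^{2}+e^{-2U+2a\varphi}d\mu^{2}
+e^{-4U}(d\zeta+\chi_{1}d\mu-\mu\,d\chi_{1})^{2}.
\]
This is a group of Iwasawa type. Here $N$ is the Heisenberg group,
$\beta=(-U,\varphi)\in\R^{2}$, the roots are $\beta_{1}-a\beta_{2}$,
$\beta_{1}+a\beta_{2}$ and $2\beta_{1}$, and
\[
\cA=\{(v_{1},v_{2}):\ |av_{2}|<v_{1}<1/2\}.
\]
To express $A$ and $B$ in terms of $y$, let
\[
\vartheta_{1}=e^{-U-a\varphi}d\chi_{1},\quad
\vartheta_{2}=e^{U+\tau-a\varphi}(d\chi_{2}-Qd\chi_{1}),\quad
\vartheta_{3}=\tfrac12e^{2U+\tau}dQ.
\]
In an orthonormal basis of $\fn$, and with suitable choices of sign, the first components
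of $A^{\fn}$ and $B^{\fn}$ are $\vartheta_{1}(\partial_{\tau})$ and
$e^{-\tau}\vartheta_{1}(\partial_{\theta})$. For $i=2,3$, the $i$th components are
$e^{-\tau}\vartheta_{i}(\partial_{\theta})$ and $\vartheta_{i}(\partial_{\tau})$. In
particular, $A$ and $B$ are periodic in $\theta$. The remaining Einstein equations are
\begin{equation}\label{eq:nu}
\nu_{\tau}=-|A|^{2}-|B|^{2},\qquad \nu_{\theta}=-2e^{\tau}\ip{A}{B}.
\end{equation}

Let $\varpi$ be the momentum obtained from $y_{\tau}$ by lowering the index with the
positive definite form $dU^{2}+d\varphi^{2}+\sum\vartheta_{i}^{2}$. Then
$e^{\tau}\ip{A}{B}=\varpi\cdot y_{\theta}$. Thus $\nu$ is periodic if and only if
\[
\mathsf{m}=\int_{S^{1}}\varpi\cdot y_{\theta}\,d\theta
\]
vanishes. This integral is conserved, by (\ref{eq:AB}). Let $\cD_{a}$ be the set of smooth data
$(y,\varpi)$ at time $\tau_{0}$ with $\mathsf{m}=0$, in the $C^{\infty}$ topology. It is a
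closed subset of a Fr\'echet space, and hence a Baire space. Since $X$ exists globally, each
element determines a Gowdy solution on $\R\times T^{3}$. The additive constant in $\nu$ plays
no role.

Parts (i)--(iii) of Theorem \ref{thm:main} apply to all these solutions. A causal curve on
which $\tau\to\infty$ satisfies $|d\theta/d\tau|\leq e^{-\tau}$. Its $\theta$-coordinate
therefore has a limit $\theta_{0}$, and the curve lies in the cone over $\theta_{0}$.

\begin{prop}\label{prop:curv}
Consider such a curve, and let $v=v(\theta_{0})$ and $\kappa=1-v_{1}+|v|^{2}$. The curve has
finite length as $\tau\to\infty$. Along it, the eigenvalues of the second fundamental form
of the surfaces of constant $\tau$, divided by their sum, converge to
\[
(p_{1},p_{2},p_{3})=\kappa^{-1}(|v|^{2}-v_{1},\ v_{1},\ 1-v_{1}).
\]
Unless $v=(0,0)$ or $v=(1,0)$, the Kretschmann scalar tends to infinity.
\end{prop}

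\textit{Proof}. Let $\ell=e^{\nu-U-\tau}$. By (\ref{eq:nu}), $d\log\ell/d\tau\to-\kappa$
along the curve, and $\kappa\geq3/4$. Thus $\ell$ decays exponentially, and the length is
finite. Consider the orthonormal frame
\[
\ell^{-1}\partial_{\tau},\quad\ell^{-1}e^{-\tau}\partial_{\theta},\quad
e^{-U}\partial_{\sigma},\quad e^{U+\tau}(\partial_{\delta}-Q\partial_{\sigma}).
\]
Its commutator coefficients, multiplied by $\ell$, are linear combinations of $1$ and of
the $\partial_{\tau}$ and $e^{-\tau}\partial_{\theta}$ derivatives of $U$, $\nu$ and $Q$,
those of $Q$ carrying the factor $e^{2U+\tau}$. They are therefore polynomials in $A$ and $B$,
as are the same derivatives of $\log\ell$. Consequently, the curvature components,
multiplied by $\ell^{2}$, are polynomials in $A$, $B$ and their $\partial_{\tau}$ and
$e^{-\tau}\partial_{\theta}$ derivatives.

By Theorem \ref{thm:main} (i), all these expressions converge to their values for the
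solution with $A\equiv v$ and $B\equiv0$. After constant rescalings, that solution is
$-dt^{2}+\sum t^{2p_{i}}dx_{i}^{2}$ with $t=\ell/\kappa$. This gives the statement about the
eigenvalues, and
\[
\ell^{4}R_{\alpha\beta\gamma\delta}R^{\alpha\beta\gamma\delta}\to
4\kappa^{4}\Big[\sum_{i}p_{i}^{2}(1-p_{i})^{2}+\sum_{i<j}p_{i}^{2}p_{j}^{2}\Big].
\]
Since $\sum p_{i}=1$, the limit is positive unless the $p_{i}$ are $1,0,0$ in some order.
That happens only for $v_{2}=0$ and $v_{1}\in\{0,1\}$. $\hfill\Box$

\begin{thm}\label{thm:emd}
Let $a\in\R$. For a dense set of data in $\cD_{a}$, the expansions (\ref{eq:exp}) hold near
every point outside a compact countable subset of $S^{1}$. For a residual set of data in
$\cD_{a}$, they hold near every point outside a compact set of Hausdorff dimension zero, the
Kretschmann scalar tends to infinity along every causal curve on which $\tau\to\infty$, and
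$(\R\times T^{3},g)$ is inextendible as a $C^{2}$ Lorentz manifold.
\end{thm}

\textit{Proof}. The evolution is a homeomorphism between the data spaces at different
times, so we may take $\tau_{0}=0$.

\textbf{The constraint}. Let $\cD'\subset\cD_{a}$ consist of the data for which
$\varphi_{\theta}$ is not supported in any closed arc of length $2$. This set is open. To see
that it is dense, choose $h=c_{1}\cos\theta+c_{2}\sin\theta\neq0$ with
$\int\varpi_{\varphi}h_{\theta}d\theta=0$, where $\varpi_{\varphi}$ is the momentum of
$\varphi$. Replacing $\varphi$ by $\varphi+th$, with $\varpi$ fixed, preserves $\mathsf{m}$.
The resulting data lie outside $\cD'$ for at most one $t$, since $h_{\theta}$ is not
supported in the union of two arcs of length $2$.

At a point of $\cD'$, choose $f_{0}$ with $\int f_{0}\varphi_{\theta}d\theta\neq0$. Near this
point, the equation $\mathsf{m}=0$ can be solved for the coefficient of $f_{0}$ in
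$\varpi_{\varphi}$. Thus $\cD'$ is locally a smooth graph over a closed hyperplane, with tangent
space $\ker d\mathsf{m}$. We verify (\ref{eq:sub}) in these charts.

Given $T\geq0$, $\theta$ and $e$, let $I$ be the arc of radius $e^{-T}$ about $\theta$. By
integrating the expressions for $A$ and $B$ and cutting off, we find a variation of
$(y,\varpi)$ at time $T$ which changes $X$ by $e$ on $I$. The variation of $\mathsf{m}$ in
a direction $(\dot{y},\dot{\varpi})$ is
$\int(\dot{\varpi}\cdot y_{\theta}-\varpi_{\theta}\cdot\dot{y})d\theta$. It can be cancelled
by a further variation supported outside $I$, unless $y$ and $\varpi$ are constant outside
$I$. In that case, uniqueness in the domain of dependence shows that $\varphi_{\theta}$
vanishes at $\tau=0$ outside an arc of length $2$. This is excluded in $\cD'$. Solving the
linearized equations to $\tau=0$, and using the conservation of $\mathsf{m}$, we obtain the
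required tangent vector.

Lemma \ref{lem:prev} therefore applies, and the proofs of parts (iv) and (v) of Theorem
\ref{thm:main} carry over to $\cD_{a}$. This gives the statements about expansions. It also
shows that $v$ vanishes nowhere for a residual set of data.

\textbf{The velocity $(1,0)$}. Interchanging $\sigma$ and $\delta$ defines a homeomorphism of
$\cD_{a}$. The transformed solution has the same dilaton, and
\[
e^{2\tilde{U}}=e^{2U}Q^{2}+e^{-2U-2\tau}.
\]
Let $\tilde{v}$ be its velocity, and suppose that $v(\theta)=(1,0)$. At this $\theta$, we
have $U=-\tau+o(\tau)$, $\varphi=o(\tau)$ and $e^{2U+\tau}Q_{\tau}\to0$. Hence
$|Q|\leq e^{\tau+o(\tau)}$ and $\tilde{U}=o(\tau)$, so that $\tilde{v}(\theta)=0$. For a
residual set of data, neither $v$ nor $\tilde{v}$ has a zero. For these data, Proposition
\ref{prop:curv} gives curvature blow up along every causal curve on which $\tau\to\infty$.

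\textbf{Inextendibility}. Suppose that such a spacetime has a proper $C^{2}$ extension, and let $x$
be a boundary point. Choose a nearby point $x'$ joined to $x$ by a timelike geodesic. The
points joined to $x'$ by short timelike geodesics form a neighbourhood of $x$, and some of
them lie in $\R\times T^{3}$. Whether or not $x'$ lies in $\R\times T^{3}$, we obtain a
timelike geodesic which leaves $\R\times T^{3}$ in finite proper time. Up to the exit point, the curvature is
bounded in a parallel frame, and $\tau\to\infty$ or $\tau\to-\infty$.

The first alternative contradicts curvature blow up. For the second, we use an idea of
Dafermos and Rendall \cite{dr}. The Killing fields $\partial_{\sigma}$ and $\partial_{\delta}$
are Jacobi fields along the geodesic, so their components in the parallel frame are bounded.
The determinant $e^{-2\tau}$ of their inner products is then bounded, which excludes
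$\tau\to-\infty$. $\hfill\Box$

\section{Conclusions and observations}

The monotonicity formulae of Lemma \ref{lem:mon} give a condition on initial data, and they
also take the place of the Gowdy to Ernst transformation in the large data theory. For the
hyperbolic plane, $V_{1}$ is the quantity $V_{0}$ of the Ernst transformed solution. In
general, the whole family $V_{c}$, $c\in\bar{\cA}$, remains monotone although no such
transformation is assumed to exist.

In two respects, our generic statements are weaker than those known in vacuum \cite{r4}. We
obtain a residual set of data rather than an open dense one, and we do not prove that the
exceptional set is generically finite. Finiteness would require following the solution
through the bounces which occur near an exceptional point. When the walls of $\cA$ do not
generate a discrete reflection group, one should not expect a single bounce to bring the
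velocity into $\cA$. Finally, Lemmas \ref{lem:lin} and \ref{lem:mean} are one-dimensional,
and it would be of interest to find a substitute for them on $\R\times T^{d}$.

\end{document}
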